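\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newcommand{\p}{\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\vp}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{{\cal L}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cT}{{\cal T}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\na}{\nabla}

\begin{document}

\begin{center}
{\Large\bf THE WESS-ZUMINO-WITTEN EQUATION AND HARMONIC MAPS IN THE SPACE OF K\"AHLER METRICS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Dirichlet problems for the Wess-Zumino-Witten equation and for harmonic maps into the space of K\"ahler metrics are shown to have $C^{1,1}$ solutions, over a base of any dimension. This regularity is optimal. Over a closed base, the associated heat flows exist for all time in the same class, and a Calabi-Yau theorem holds for fibrations. The proofs extend the method of parabolic $C$-subsolutions to an operator which is not a symmetric function of eigenvalues.
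\end{abstract}

\section{Introduction}

Many equations for Hermitian metrics on vector bundles have a counterpart in which $GL(r,{\bf C})/U(r)$ is replaced by the space ${\cal H}$ of K\"ahler potentials of a compact manifold. Geodesics in ${\cal H}$, and solutions of the Wess-Zumino-Witten (WZW) equation over a Riemann surface, satisfy a homogeneous complex Monge-Amp\`ere equation \cite{D99}. Their $C^{1,1}$ regularity is due to Chen \cite{Ch}, B\l ocki \cite{B12} and Chu-Tosatti-Weinkove \cite{CTW}. The Monge-Amp\`ere structure is lost for the WZW equation over a base of higher complex dimension, and for harmonic maps from a manifold of real dimension at least two. Here Rubinstein-Zelditch \cite{RZ} solved the harmonic map problem for toric manifolds, and Wu \cite{W1,W2} constructed continuous solutions by the Perron method. To our knowledge, no general bound for their second derivatives was known. The long-time existence of the corresponding heat flow has also remained open, and enters as a hypothesis in \cite{WW}. We solve both problems in the class $C^{1,1}$, using the parabolic $C$-subsolutions of Phong and T\^o \cite{PT}.

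\medskip
Let $\pi:Y\to B$ be a proper holomorphic submersion, with connected fibers of dimension $n\geq1$, over a compact connected K\"ahler manifold $(B,\eta)$ of dimension $m\geq 1$. We write $\eta$ also for $\pi^*\eta$. If $\theta=i\theta_{A\bar B}dz^A\wedge d\bar z^B$ is a real $(1,1)$-form which is positive on the fibers, put $\theta(\xi,\bar\xi)=\theta_{A\bar B}\xi^A\bar\xi^B$ and
\begin{equation}\label{s}
s(\theta)=\min\sum_{a=1}^m\theta(\hat h_a,\overline{\hat h_a}).
\end{equation}
The minimum is over all lifts $\hat h_a\in T^{1,0}Y$ of an $\eta$-unitary basis. It is attained by the {\it $\theta$-horizontal} lifts, those which are $\theta$-orthogonal to the fiber. Thus $s$ is concave and non-decreasing in $\theta$, and
\begin{equation}\label{wedge}
\theta^{n+1}\wedge\eta^{m-1}=\frac{n+1}{m}\,s(\theta)\,\theta^n\wedge\eta^m.
\end{equation}

Fix a smooth closed real $(1,1)$-form $\chi$ which is positive on the fibers. We allow $B$ to have a smooth boundary. In that case $\pi,\eta,\chi$ are assumed to extend slightly beyond it, and $\p Y=\pi^{-1}(\p B)$. A function $\vp$ is {\it admissible} if $\chi_\vp=\chi+\ddb\vp$ is positive on the fibers. The WZW equation and its heat flow are
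\begin{equation}\label{wzw}
s(\chi_\vp)=0\qquad{\rm and}\qquad \p_t\vp=s(\chi_\vp).
\end{equation}
Up to an additive constant, they are also called the geodesic-Einstein equation and flow \cite{FLW,WW}. For projectivized bundles they contain the Hermitian-Yang-Mills equation and Donaldson's heat flow. Both are degenerate, so we begin with a weak formulation.

\begin{definition}\label{weak}
An upper semicontinuous function $\psi$ with values in $[-\infty,\infty)$ is a weak subsolution of the flow in {\rm(\ref{wzw})} if, whenever $q$ is smooth and $\psi-q$ has a finite local maximum at an interior point, we have at that point
\[
\sum_a\chi_q(\hat h_a,\overline{\hat h_a})\geq\p_tq
\]
for all lifts $\hat h_a$ of a unitary basis. For the stationary equation, $\psi$ and $q$ are taken independent of $t$.
\end{definition}

\begin{theorem}\label{T1}
Assume that $\p B\neq\emptyset$, and let $\vp_0\in C^\infty(\p Y)$ be admissible on the fibers over $\p B$. Let $U$ be the supremum of all weak subsolutions of $s(\chi_\vp)=0$ which are at most $\vp_0$ on $\p Y$. Then $U\in C^{1,1}(Y)$, $U=\vp_0$ on $\p Y$, $\chi_U\geq0$ on the fibers, and
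\begin{equation}\label{ae1}
\chi_U^{n+1}\wedge\eta^{m-1}=0\qquad\mbox{almost everywhere.}
\end{equation}
\end{theorem}

No convexity of $\p B$ and no curvature condition is required, and the complex structure of the fibers may vary. The examples of Darvas-Lempert \cite{DL} show that $C^{1,1}$ cannot be replaced by $C^2$ (see \S4.3).

\begin{theorem}\label{T2}
Assume that $\p B=\emptyset$, and let $\vp_0\in C^\infty(Y)$ be admissible. Let $U$ be the supremum of all weak subsolutions of the flow on $Y\times[0,\infty)$ which are at most $\vp_0$ at $t=0$. Then $U(\cdot,0)=\vp_0$,
\[
|\p_tU|\leq\max_Y|s(\chi_{\vp_0})|,\qquad \sup_{0\leq t\leq T}\|U(\cdot,t)\|_{C^{1,1}(Y)}<\infty\quad\mbox{for all }T<\infty,
\]
$\chi_U\geq0$ on the fibers, and
\begin{equation}\label{ae2}
\chi_U^{n+1}\wedge\eta^{m-1}=\frac{n+1}{m}\,\p_tU\,\chi_U^n\wedge\eta^m\qquad\mbox{almost everywhere.}
\end{equation}
A smooth admissible solution with initial value $\vp_0$ agrees with $U$ as long as it exists.
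\end{theorem}

Both theorems follow from estimates, uniform in $\e\in(0,1]$, for the strictly parabolic equation
\begin{equation}\label{flow}
\p_t\vp=s(\chi_\vp)-\frac{\e\,\Omega}{\chi_\vp^n\wedge\eta^m},
\end{equation}
where $\Omega$ is a smooth volume form on $Y$. Add to $\chi_\vp$ a multiple of a non-negative form of rank one, and let the multiple tend to infinity. The smallest possible limit of the right hand side of (\ref{flow}) is then $s(\chi_\vp)$. The criterion in \cite[Lemma 8]{PT} therefore suggests the following definition.

\begin{definition}\label{Csub}
An admissible function $\underline\vp$ is a parabolic $C$-subsolution of {\rm(\ref{flow})} if $s(\chi_{\underline\vp})-\p_t\underline\vp\geq\delta$ for some constant $\delta\in(0,1]$.
\end{definition}

This condition does not involve $\e$. On a closed base, a stationary subsolution may be ruled out by cohomology, but $\vp_0-\Lambda t$ is a subsolution for all large $\Lambda$. This is why Theorem \ref{T2} needs no hypothesis. When a stationary subsolution does exist, the flow (\ref{flow}) converges:

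\begin{theorem}\label{T3}
Assume that $\p B=\emptyset$, $s(\chi)>0$, and $\int_Y\Omega=\int_Ys(\chi)\chi^n\wedge\eta^m$. Then for any smooth admissible initial value, the flow {\rm(\ref{flow})} with $\e=1$ exists for all time and converges in $C^\infty$ to an admissible solution of
\[
\chi_\vp^{n+1}\wedge\eta^{m-1}=\frac{n+1}{m}\,\Omega .
\]
This solution is unique up to a constant.
\end{theorem}

By (\ref{wedge}), the existence of a representative with $s>0$ is also necessary. For $m=1$ the solvability is Yau's theorem \cite{Y}. For $m\geq2$ the form $\chi_\vp$ need not be positive on $Y$.

Finally, let $(X,\omega_0)$ be a compact connected K\"ahler manifold of dimension $n$, and $N$ a compact connected Riemannian manifold. A map $\vp:N\to{\cal H}$ is harmonic for the Mabuchi metric if
\begin{equation}\label{tension}
\Delta_N\vp-\sum_a|\p_X(e_a\vp)|^2_{\omega_\vp}=0,\qquad \omega_\vp=\omega_0+i\p_X\bar\p_X\vp,
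\end{equation}
where $e_a$ is an orthonormal frame of $N$.

\begin{theorem}\label{T4}
If $\p N\neq\emptyset$, every smooth map $\p N\to{\cal H}$ extends to a function $U\in C^{1,1}(N\times X)$ with $\omega_U\geq0$ and
\begin{equation}\label{ae3}
(\Delta_NU)\,\omega_U^n=n\sum_a i\p_X(e_aU)\wedge\bar\p_X(e_aU)\wedge\omega_U^{n-1}\qquad\mbox{almost everywhere.}
\end{equation}
If $\p N=\emptyset$, the harmonic map heat flow, obtained by replacing $\Delta_N$ by $\Delta_N-\p_t$ in {\rm(\ref{ae3})}, has a solution for all time with any smooth initial map. It is Lipschitz in $t$ and bounded in $C^{1,1}(N\times X)$ on finite time intervals. In both cases the solution is the supremum of the weak subsolutions with the given data.
\end{theorem}

Elliptic $C$-subsolutions are due to Guan \cite{G14} and Sz\'ekelyhidi \cite{Sze}. From the parabolic theory of \cite{PT} we take Definition \ref{Csub}, the form of the alternative in Lemma \ref{key} below, and the $C^0$ estimate and convergence argument for Theorem \ref{T3}. These works treat symmetric functions of the eigenvalues of $\chi_\vp$ with respect to a metric on the whole manifold, as do the recent existence theorems for Hessian type equations in \cite{CNX,FLZZ}. Their second order estimates do not apply here, because $\eta$ is degenerate on $Y$. Approximate solutions of the WZW equation over closed bases have been constructed by Finski \cite{F} by a different method.

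The main difficulty is that $s$ is linear in the base block of the Hessian, so that concavity does not control the third order terms produced by the logarithm of the largest eigenvalue. We compare the real Hessian instead with a tensor in which the subsolution enters multiplicatively along the fibers, as in \cite{Y}, and additively along the base. We differentiate the equation along holomorphic vector fields, in the spirit of the use of automorphisms by Bedford-Taylor \cite{BT}, and third derivatives never have to be estimated. The gradient term in the test tensor plays the same role as in \cite{CTW}. The boundary barriers follow \cite{CKNS,G98,Ch}.

\section{A Priori Estimates}

In this section $\vp$ is a smooth admissible solution of (\ref{flow}), with $0<\e\leq1$, in one of two situations:

\smallskip
(P) $\p B=\emptyset$, and $\vp$ is defined on $Y\times[0,T]$;

(D) $\p B\neq\emptyset$, $\vp$ is independent of $t$, and $\vp=0$ on $\p Y$.

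\smallskip\noindent
By {\it the boundary} we mean $Y\times\{0\}$ in case (P) and $\p Y$ in case (D). We assume that $-\Lambda t$ is a parabolic $C$-subsolution, that is $s(\chi)+\Lambda\geq\delta$, with $\Lambda=0$ in case (D). We put
\[
v=\vp+\Lambda t-\inf(\vp+\Lambda t)\geq0 .
\]
All constants may depend on $\pi,\eta,\chi,\Omega,\delta$. Except in \S2.7, they do not depend on $\e$.

\subsection{The estimate provided by the subsolution}

Let $\xi^v$ be the vertical part of a vector $\xi$ for the splitting into vertical and $\chi$-horizontal vectors. Define a Hermitian metric $\omega$ on $Y$ by $|\xi|^2=\chi(\xi^v,\overline{\xi^v})+|\pi_*\xi|^2_\eta$. For a real vector $V=\xi+\bar\xi$ set $|V|=|\xi|$. This defines a Riemannian metric $g$, with Levi-Civita connection $\na$.

Let $G$ be the restriction of $\chi_\vp$ to the fibers, and $h_a$ the $\chi_\vp$-horizontal lifts of a unitary basis. Write $\Omega=e^f\chi^n\wedge\eta^m$ and $\sigma=\e e^f/\det_\chi G$, so that (\ref{flow}) reads $\p_t\vp=s(\chi_\vp)-\sigma$. The linearized operator and its quadratic form on real functions are
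\[
\cL\psi=\sum_a\ddb\psi(h_a,\bar h_a)+\sigma G^{i\bar j}\psi_{i\bar j}-\p_t\psi,\qquad
|\p\psi|_\cL^2=\sum_a|h_a\psi|^2+\sigma G^{i\bar j}\psi_i\psi_{\bar j}.
\]
The $\omega$-trace of the coefficients is
\[
\cF=m+\tau+\sigma\,\tr_G\chi\geq1,\qquad \tau=\sum_a|h_a^v|^2 .
\]
For $\psi$ independent of $t$ we have $|\cL\psi|\leq C\cF\|\psi\|_{C^2}$ and $|\p\psi|^2_\cL\leq C\cF|d\psi|^2$. If $\psi$ is a function on the base, then $\cL\psi=\Delta_\eta\psi$, with no factor $\cF$.

The next lemma is the analogue of \cite[Lemma 3]{PT}. Set $C_0=(n+1)(2n+2)^n\sup e^f$.

\begin{lemma}\label{key}
There are constants $\kappa,K>0$ and a subset $E$ of the domain of $\vp$ such that $\sigma\leq K\cF$ everywhere, and
\[
-\cL v\geq\kappa\cF\quad\mbox{outside }E,\qquad -\cL v\geq\kappa\cF-K\quad\mbox{on }E.
\]
On $E$ we have $\cF\leq K$, $G\leq K\chi$, and $|\p\psi|_\cL^2\geq K^{-1}|d\psi|^2$ for all real $\psi$. If $s(\chi)+\Lambda\geq C_0+m$, we can take $E=\emptyset$.
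\end{lemma}

\noindent{\it Proof.} Since $\sum_a\chi(h_a,\bar h_a)=s(\chi)+\tau$, the equation gives
\begin{equation}\label{Lv}
-\cL v=s(\chi)+\Lambda+\tau+\sigma\,\tr_G\chi-(n+1)\sigma .
\end{equation}
If $\tr_G\chi<2n+2$, then $G>\chi/(2n+2)$ and so $(n+1)\sigma\leq C_0$. Hence $(n+1)\sigma\leq\frac12\sigma\,\tr_G\chi+C_0$ at every point. This proves the bound on $\sigma$ and the last assertion. In general, let
\[
E=\{\sigma>\delta/(2n+2),\ \ \tr_G\chi<2n+2,\ \ \tau<2C_0\}.
\]
Outside $E$, the term $(n+1)\sigma$ is at most one of $\delta/2$, $\frac12\sigma\,\tr_G\chi$, $\tau/2$. So (\ref{Lv}) is at least $\kappa\cF$, with $\kappa=\delta/2m$. On $E$, $\sigma$ is bounded above and below and $G$ is bounded below. Since $\det_\chi G=\e e^f/\sigma$, $G$ is also bounded above. The $h_a$ are bounded there too, and the remaining assertions follow. Q.E.D.

\subsection{Differentiation along holomorphic vector fields}

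An {\it adapted chart} at $p\in Y$ is a system of holomorphic coordinates $(w^a,z^i)$ centered at $p$, with $\pi(w,z)=w$ and $\eta_{a\bar c}=\delta_{ac}+O(|w|^2)$. Write $\chi=\ddb\rho$ and $u=\rho+\vp$. Then (\ref{flow}) becomes
\begin{equation}\label{local}
\p_tu=\eta^{a\bar c}(w)S_{a\bar c}-\frac{\e\,e^{k(w,z)}}{\det(u_{i\bar j})},\qquad S_{a\bar c}=u_{a\bar c}-u_{a\bar j}G^{i\bar j}u_{i\bar c}.
\end{equation}
By compactness, the charts can be chosen of uniform size, with uniform bounds for all derivatives of $\rho,k,\eta,g$. If $H_a$ is the $\chi_\vp$-horizontal lift of $\p/\p w^a$, then
\begin{equation}\label{SH}
S_{a\bar c}=H_a(u_{\bar c}).
\end{equation}

\begin{lemma}\label{diff}
In an adapted chart at $p$, let $V=\Xi+\bar\Xi$ with $\Xi=\xi^a\p_a+\Xi^i\p_i$, where the $\xi^a$ are constants and the $\Xi^i$ are complex affine functions of $(w,z)$. Set $d=2\,{\rm Re}\sum_i\p_i\Xi^i$. Then
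\begin{align}
\cL(Vu)&=\sigma(Vk+d)-(V\eta^{a\bar c})S_{a\bar c}&&\mbox{in the chart,}\label{first}\\
\cL(VVu)&\geq\sigma\,VVk-(VV\eta^{a\bar c})S_{a\bar c}&&\mbox{at }p.\label{second}
\end{align}
\end{lemma}

\noindent{\it Proof.} The flow $\Phi_r$ of $V$ is holomorphic and covers the translation $w\mapsto w+r\xi$. The squared modulus of its Jacobian along the fibers is $e^{rd}$. Hence $u^r=u\circ\Phi_r$ satisfies
\[
\p_tu^r=\eta^{a\bar c}(w+r\xi)\,S_{a\bar c}[u^r]-\e\exp\big(k\circ\Phi_r+rd-\log\det(u^r_{i\bar j})\big).
\]
One derivative at $r=0$ gives (\ref{first}). Now differentiate twice and evaluate at $p$, where $V\eta^{a\bar c}=0$. By the concavity of $s$, the second derivative of the first term on the right is at most
\[
(VV\eta^{a\bar c})S_{a\bar c}+\sum_a\ddb(VVu)(h_a,\bar h_a).
\]
By the convexity of $\exp$ and the concavity of $\log\det$, the second derivative of $\e\exp(\cdots)$ is at least $\sigma\big(VVk-G^{i\bar j}(VVu)_{i\bar j}\big)$. This gives (\ref{second}). Q.E.D.

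\medskip
Greek indices will refer to the real coordinates of the chart. Applying (\ref{first}) to coordinate fields and using $\sigma\leq K\cF$, we get
\begin{equation}\label{Lmu}
|\cL\vp_\mu|\leq C\cF\quad\mbox{at }p,\qquad |\cL\vp_\mu|\leq C(\cF+|S|)\quad\mbox{in the chart.}
\end{equation}

We shall choose $\Xi$ as follows. Given a constant vertical field $\zeta=\zeta^i\p_i\neq0$, a number $A\geq1$ and a time $t_0$, let $\ell$ be the complex linear function of $(w,z)$ for which
\begin{equation}\label{ell}
\p\big(Av+\log|(1+\ell)\zeta|^2\big)=0\quad\mbox{at }(p,t_0).
\end{equation}
Since $\log|1+\ell|^2$ is pluriharmonic, we then have at $(p,t_0)$
\begin{equation}\label{weight}
\cL\big(e^{Av}|(1+\ell)\zeta|^2\big)\leq e^{Av}|\zeta|^2\,(A\cL v+C\cF),
\end{equation}
where $C$ does not depend on $A$ or $\ell$. If $\zeta=0$ we take $\ell=0$.

\subsection{$C^0$ Estimates}

Using the $\chi$-horizontal lifts in (\ref{s}), we see that
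\begin{equation}\label{subh}
\tr_\omega\chi+\Delta_\omega\vp=\tr_\omega\chi_\vp\geq s(\chi_\vp)=\p_t\vp+\sigma .
\end{equation}

\begin{lemma}\label{C0}
{\rm(a)} In case {\rm(P)}, $\p_t\vp$ stays between its initial minimum and maximum, and $\p_t^2\vp\leq C$, where $C$ depends on the initial value but not on $T$.

{\rm(b)} In case {\rm(D)} with $s(\chi)\geq C_0+m$, we have $0\leq\vp\leq C$ on $Y$ and $|\na\vp|\leq C$ on $\p Y$.

{\rm(c)} Under the hypotheses of Theorem \ref{T3}, $|\vp|\leq C$, where $C$ depends on the initial value but not on $T$.
\end{lemma}

\noindent{\it Proof.} (a) The right hand side of (\ref{flow}) is concave in $\chi_\vp$. Thus $\cL\p_t\vp=0$ and $\cL\p_t^2\vp\geq0$, and the maximum principle applies.

(b) By Lemma \ref{key}, $\cL\vp<0$, so $\vp\geq0$. By (\ref{subh}), $\vp\leq\overline\vp$, where $\Delta_\omega\overline\vp=-\tr_\omega\chi$ and $\overline\vp=0$ on $\p Y$. Both claims follow.

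(c) We follow \cite[Lemma 1 and \S4.5]{PT}, which build on B\l ocki \cite{B05}. Let
\[
I(\vp)=\frac1{n+1}\sum_{j=0}^n\int_Y\vp\,\chi_\vp^j\wedge\chi^{n-j}\wedge\eta^m .
\]
By (\ref{wedge}), Stokes' theorem and the normalization of $\Omega$,
\begin{equation}\label{cons}
\frac{d}{dt}I(\vp)=\int_Y\p_t\vp\,\chi_\vp^n\wedge\eta^m=0 .
\end{equation}
After adding a constant to $\vp$, we may assume that $I(\vp)=0$. The measures appearing in $I$ are positive and have the same mass. Hence at each time
\begin{equation}\label{norm}
\sup_Y\vp\geq0,\qquad \int_Y\vp\,\chi^n\wedge\eta^m\leq-n\inf_Y\vp\int_Y\chi^n\wedge\eta^m .
\end{equation}
By (a) and (\ref{subh}), $\Delta_\omega\vp\geq-C$. Green's formula for the Gauduchon metric conformal to $\omega$ then gives
\begin{equation}\label{L1}
\int_Y(\sup_Y\vp-\vp)\,\chi^n\wedge\eta^m\leq C .
\end{equation}
In view of (\ref{norm}) and (\ref{L1}), it suffices to bound $\vp$ from below.

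Let $-L=\vp(p,t_0)$ be the minimum of $\vp$ on $Y\times[0,T]$. By (a) we may assume that $t_0>1$. Take a holomorphic coordinate ball $\{|x|\leq1\}$ centered at $p$. For a small $\gamma>0$, set $W=\vp+\gamma(|x|^2+t_0-t)$ on $\{|x|\leq1\}\times[t_0-1,t_0]$. Then $W(0,t_0)=-L$, and $W\geq-L+\gamma$ on the parabolic boundary. The parabolic Alexandrov-Bakelman-Pucci inequality of Tso \cite{Ts} states that for such a function
\begin{equation}\label{ABP}
c\,\gamma^{2n+2m+1}\leq\int_{\cal C}|\p_tW|\det D^2W,\qquad {\cal C}=\{W\leq-L+\gamma,\ \p_tW\leq0,\ D^2W\geq0\}.
\end{equation}

Choose $C_1$ with $\ddb|x|^2\leq C_1\omega$. Fix $\gamma$ so small that $\chi'=\chi-C_1\gamma\omega$ satisfies $\chi'\geq\chi/2$ on the fibers and $s(\chi')\geq2\gamma$. On ${\cal C}$ we have $\p_t\vp\leq\gamma$ and
\[
\theta:=\chi_\vp-\chi'\geq\ddb W\geq0 .
\]
Thus $G\geq\chi/2$ and $\sigma=s(\chi_\vp)-\p_t\vp\geq\gamma$. As $\sigma\det_\chi G=e^f$, it follows that $G$, $\sigma$ and $s(\chi_\vp)$ are bounded on ${\cal C}$. So $\theta$ is bounded on the fibers, and $\sum_a\theta(h_a,\bar h_a)\leq s(\chi_\vp)-s(\chi')\leq C$.

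The $h_a$ together with a unitary vertical basis differ from an $\omega$-unitary basis by a unipotent matrix. Hadamard's inequality therefore gives $\det_\omega\theta\leq C$. Since $\det D^2W\leq C\det(W_{A\bar B})^2$ where $D^2W\geq0$, the integrand in (\ref{ABP}) is bounded, and $|{\cal C}|\geq c>0$. On ${\cal C}$ we have $\sup_Y\vp-\vp\geq L-\gamma$. Integrating (\ref{L1}) over $[t_0-1,t_0]$ now bounds $L$. Q.E.D.

\subsection{$C^1$ Estimates}

\begin{lemma}\label{C1}
We have $G\leq C\chi$ and $|\na\vp|\leq C$, where $C$ depends on $\sup v$ and on bounds for $G$ and $|\na\vp|$ on the boundary.
\end{lemma}

\noindent{\it Proof.} Let $M$ be the maximum of $e^{-Av}G(\zeta,\bar\zeta)$ over all points and all unit vertical vectors $\zeta$. Suppose that it is attained at $(p,t_0,\zeta)$, away from the boundary. Let $\Xi=(1+\ell)\zeta$, with $\ell$ as in (\ref{ell}). Adding the inequalities (\ref{second}) for $\Xi$ and $i\Xi$ gives
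\[
\cL\big(G(\Xi,\bar\Xi)\big)\geq\sigma\,k_{i\bar j}\zeta^i\bar\zeta^j\geq-C\cF .
\]
The function $G(\Xi,\bar\Xi)-Me^{Av}|\Xi|^2$ has a maximum at $(p,t_0)$. By (\ref{weight}),
\[
0\geq-C\cF+Me^{Av}(-A\cL v-C\cF).
\]
Take $A=(C+1)/\kappa$. If $(p,t_0)\notin E$, we get $M\leq C$. If $(p,t_0)\in E$, then $M\leq K$. Thus $G\leq C\chi$. The Laplacian of $\vp$ on each fiber is now bounded. By linear elliptic estimates on the fibers, so is the squared norm $\Gamma$ of the gradient of $\vp$ along the fibers.

For a real unit vector $e\in TB$, let $e^H$ be its $\chi$-horizontal lift. Consider
\[
e^H\vp+\Gamma+\tfrac12(A'-v)^2,\qquad A'>\sup v .
\]
Suppose that its maximum over all points and all $e$ is attained at $(p,t_0,e)$, away from the boundary, and let $D=e^H\vp(p,t_0)\geq0$. In an adapted chart at $p$, extend $e$ with constant coefficients. Then $|e|_\eta=1+O(|w|^2)$ and $e^H=e+r^\mu\p_\mu$, where $\mu$ runs over the real fiber coordinates and the $r^\mu$ are smooth. Put $\cQ_0=\sum_\mu|\p\vp_\mu|_\cL^2$, summed over the same $\mu$. Since these $\vp_\mu$ are bounded, (\ref{Lmu}) gives at $(p,t_0)$
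\[
\cL\Gamma\geq c\,\cQ_0-C\cF,\qquad
\cL\big(|e|_\eta^{-1}e^H\vp\big)\geq-C\cF-C\sqrt{\cF\cQ_0}-CD .
\]
The last term has no factor $\cF$, because $|e|_\eta$ is a function on the base. Next, $h_a$ differs from the $\chi$-horizontal lift by $h_a^v$, so
\[
|\p v|_\cL^2\geq\sum_a|h_a\vp|^2\geq cD^2-C\cF .
\]
The maximum principle yields
\[
0\geq cD^2-CD-C\cF+(A'-v)(-\cL v).
\]
With $A'=\sup v+C/\kappa$, Lemma \ref{key} gives $cD^2-CD\leq A'K$. So $D$ is bounded, and with it the horizontal gradient at every point. Q.E.D.

\subsection{$C^2$ Estimates}

\begin{lemma}\label{C2}
The real Hessian satisfies $|\na^2\vp|\leq C$, where $C$ depends on $\sup v$, on $\sup|\p_t\vp|$, and on bounds for $|\na\vp|$ and $|\na^2\vp|$ on the boundary.
\end{lemma}

\noindent{\it Proof.} By Lemma \ref{C1}, $|\na\vp|\leq C$. For constants $A,A_1\geq1$, $M>0$ and $\lambda\in{\bf R}$, set $R=Me^{Av}$ and $P=\lambda+A_1v$. Consider the quadratic form on real tangent vectors
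\begin{equation}\label{Theta}
\Theta(V)=\na^2\vp(V,V)+|\na\vp|^2|V|^2-R\,|V^v|^2-P\,|\pi_*V|^2 .
\end{equation}
We shall use it twice: first when $\Theta\leq0$ on all vertical vectors, and then when $\Theta\leq0$ on all vectors. In either situation, suppose that $\Theta(V_0)=0$ at a point $(p,t_0)$ away from the boundary, where $V_0$ is a unit vector, vertical in the first situation.

In an adapted chart at $p$, let $\p_a+r_a^i\p_i$ be the $\chi$-horizontal lift of $\p_a$. Let $\xi$ and $\zeta$ be the base and vertical components of the $(1,0)$-part of $V_0$, so that $|\xi|^2+|\zeta|^2=1$ at $p$. Extend $V_0$ by
\[
V=\Xi+\bar\Xi,\qquad \Xi=\xi^a\big(\p_a+r_a^i(p)\p_i\big)+(1+\ell)\zeta^i\p_i ,
\]
with $\ell$ as in (\ref{ell}). This field is vertical if $\xi=0$. So in both situations $\Theta(V)$ has a maximum at $(p,t_0)$, and $\cL\Theta(V)\leq0$ there. All computations below are made at this point.

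We write $c,C$ for constants independent of $A,A_1,M,\lambda$, and $C_A$ for constants which may also depend on $A$. The coefficients of $\ell$ are bounded by $C_A$. Put $\cQ=\sum_\mu|\p\vp_\mu|^2_\cL$, summed over all real coordinates.

\subsubsection{The Hessian and gradient terms}

We have $\na^2\vp(V,V)=VVu-VV\rho-(\na_VV)\vp$. By (\ref{SH}), $|S|\leq C(\sqrt\cQ+\sqrt\cF)$, so (\ref{second}) gives
\[
\cL(VVu)\geq-C_A\cF-C\sqrt\cQ .
\]
The function $VV\rho$ and the vector field $\na_VV$ have $C^2$ norms at most $C_A$. Together with (\ref{Lmu}), this gives
\[
|\cL(VV\rho)|+|\cL((\na_VV)\vp)|\leq C_A(\cF+\sqrt{\cF\cQ}).
\]
Finally $|\na\vp|^2|V|^2=|V|^2g^{\mu\nu}\vp_\mu\vp_\nu$ is a positive definite quadratic form in the $\vp_\mu$, whose coefficients have $C^2$ norms at most $C_A$. By (\ref{Lmu}) again, $\cL$ applied to it is at least $2c\,\cQ-C_A(\cF+\sqrt{\cF\cQ})$. Therefore
\begin{equation}\label{a}
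\cL\big(\na^2\vp(V,V)+|\na\vp|^2|V|^2\big)\geq c\,\cQ-C_A\cF .
\end{equation}

\subsubsection{The vertical term}

The vertical part of $\Xi$ is $(1+\ell)\zeta+\xi^a(r^i_a(p)-r^i_a)\p_i$. Hence $|V^v|^2=|(1+\ell)\zeta|^2+q$, where $q(p)=0$ and the first two derivatives of $q$ are bounded by $C_A(|\zeta||\xi|+|\xi|^2)$. Since $|dR|\leq C_AR$,
\[
\cL(Rq)\leq C_AR\cF(|\zeta||\xi|+|\xi|^2)\leq R\cF|\zeta|^2+C_AR\cF|\xi|^2 .
\]
Combined with (\ref{weight}), this gives
\begin{equation}\label{b}
\cL\big(R|V^v|^2\big)\leq R|\zeta|^2(A\cL v+C\cF)+C_AR\cF|\xi|^2 .
\end{equation}

\subsubsection{The horizontal term}

The function $|\pi_*V|^2=\eta_{a\bar c}(w)\xi^a\bar\xi^c$ comes from the base and is critical at $p$. So
\begin{equation}\label{c}
\cL\big(P|\pi_*V|^2\big)\leq A_1|\xi|^2\cL v+C|P||\xi|^2 .
\end{equation}
We have no bound for $P$ yet, and must eliminate the last term. If $\xi\neq0$, we are in the second situation, and $V_0$ lies in the kernel of the semidefinite form $\Theta$. We pair it with $Z=\xi^aH_a+\overline{\xi^aH_a}$, which satisfies $\pi_*Z=\pi_*V_0$ and $|Z|\leq|\xi|\sqrt\cF$. This gives
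\[
P|\xi|^2=\na^2\vp(V_0,Z)+|\na\vp|^2g(V_0,Z)-R\,g(V_0^v,Z^v).
\]
Since $|Z\vp_\mu|\leq2|\xi|\,|\p\vp_\mu|_\cL$, we find
\[
|P||\xi|^2\leq C|\xi|(\sqrt\cQ+\sqrt\cF)+R|\zeta||\xi|\sqrt\cF .
\]
The last term of (\ref{c}) therefore satisfies
\begin{equation}\label{d}
C|P||\xi|^2\leq\frac c2\,\cQ+C\cF+R|\zeta|^2\cF+CR|\xi|^2 .
\end{equation}

\subsubsection{Choice of the constants}

From (\ref{a})--(\ref{d}) we obtain
\begin{equation}\label{main}
0\geq\frac c2\,\cQ-C_A\cF+R|\zeta|^2(-A\cL v-C\cF)+|\xi|^2(-A_1\cL v-C_AR\cF).
\end{equation}
Fix $A=(C+1)/\kappa$, and let $C_*$ be the resulting value of $C_A$. Assume that
\begin{equation}\label{choice}
M>C_*,\qquad\mbox{and either}\quad\xi=0\quad\mbox{or}\quad\kappa A_1\geq C_*\sup R+M .
\end{equation}
Outside $E$, the right hand side of (\ref{main}) is at least $(M-C_*)\cF>0$, because $R\geq M$. Hence $(p,t_0)\in E$. There $\cQ\geq c|\na^2\vp|^2-C$ by Lemma \ref{key}, and (\ref{main}) gives
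\begin{equation}\label{onE}
|\na^2\vp|^2\leq C(1+R|\zeta|^2+A_1|\xi|^2)\quad\mbox{at }(p,t_0).
\end{equation}

Let $M_0$ be the smallest value of $M$ for which $\Theta\leq0$ on all vertical vectors. If $M_0>C_*$, then for $M=M_0$ there is a vertical unit vector $V_0$ with $R=\na^2\vp(V_0,V_0)+|\na\vp|^2$. If it lies over the boundary, $R$ is bounded at that point. Otherwise (\ref{onE}) gives $R\leq C(1+\sqrt R)$. In all cases $M_0\leq C$.

Now fix $M=\max(M_0,C_*)+1$, so that $\Theta(V)\leq-|V|^2$ for vertical $V$, and fix $A_1$ as in (\ref{choice}). Let $\lambda$ be the smallest number for which $\Theta\leq0$ on all vectors. There is a unit vector $V_0$ with $\Theta(V_0)=0$, and it has $\xi\neq0$. At its base point $|\na^2\vp|\leq C$, either by the boundary bound or by (\ref{onE}). Splitting $V_0$ into its vertical and horizontal parts, we get
\[
0=\Theta(V_0)\leq-|\zeta|^2+C|\zeta||\xi|+(C-\lambda)|\xi|^2,
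\]
and so $\lambda\leq C$. Thus $\na^2\vp\leq Cg$ everywhere. Since $\Delta_\omega$ is a fixed elliptic operator and $\Delta_\omega\vp\geq-C$ by (\ref{subh}), the lower bound follows. Q.E.D.

\subsection{Boundary Estimates}

\begin{lemma}\label{bdry}
In case {\rm(D)} with $s(\chi)\geq C_0+m$, we have $|\na^2\vp|\leq C$ on $\p Y$.
\end{lemma}

\noindent{\it Proof.} On $\p Y$ we have $G=\chi$. By Lemmas \ref{key}, \ref{C0} and \ref{C1}, we know that $\vp\geq0$, $\cL\vp\leq-\kappa\cF$ and $|\na\vp|\leq C$.

Take an adapted chart at $p\in\p Y$, with $w^m=x+iy$, such that $\p_x$ is the inner normal of $\p B$ at $\pi(p)$. Locally $B=\{x\geq b\}$, where $b$ is a function of the other real base coordinates which vanishes to second order at $0$. For each real coordinate $\mu$ of $Y$ other than $x$, set $T_\mu=\p_\mu+b_\mu\p_x$. Then $T_\mu\vp=0$ on $\p Y$. We work in $Y_r=Y\cap\{|w|^2+|z|^2<r^2\}$, and put
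\[
\cT=\sum_\mu|\p(T_\mu\vp)|_\cL^2,\qquad J=\sum_a|H_a\vp_x| .
\]
As $b$ is a function on the base, (\ref{Lmu}) gives $|\cL(T_\mu\vp)|\leq C(\cF+|S|+J)$.

We claim that $|S|+J\leq C(\cF+\sqrt\cT)$ if $r$ is small. Write $J'=\cF+\sqrt\cT+rJ$. For $\mu\neq x$ we have $|H_a\vp_\mu|\leq CJ'$, because $|b_\mu|\leq Cr$. By (\ref{SH}), $|S_{a\bar c}|\leq CJ'$ whenever $c<m$. Since $S$ is Hermitian, the same holds for all $(a,c)\neq(m,m)$. The equation $\eta^{a\bar c}S_{a\bar c}=\sigma\leq K\cF$ then gives $|S|\leq CJ'$. Finally $\p_x=2\p_{\bar m}-i\p_y$, so
\[
H_a\vp_x=2S_{a\bar m}-2H_a\rho_{\bar m}-iH_a\vp_y ,
\]
and $J\leq CJ'$. The claim follows once $Cr\leq\frac12$. We fix such an $r$.

Thus $|\cL(T_\mu\vp)|\leq C(\cF+\sqrt\cT)$. Consider
\[
\Psi=\pm T_\nu\vp+\sum_\mu(T_\mu\vp)^2-A_2(|w|^2+|z|^2)-A_3\vp .
\]
For $A_2$ large, $\Psi\leq0$ on $\p Y_r$. For $A_3$ large compared with $A_2$,
\[
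\cL\Psi\geq2\cT-C\sqrt\cT-C(1+A_2)\cF+A_3\kappa\cF>0 .
\]
Hence $\Psi\leq0$ in $Y_r$. Since $\Psi(p)=0$, we get $|\vp_{x\nu}(p)|\leq A_3\vp_x(p)\leq C$ for $\nu\neq x$. The derivatives $\vp_{\mu\nu}(p)$ with $\mu,\nu\neq x$ are bounded because $T_\mu T_\nu\vp=0$ on $\p Y$. Lastly, $G=\chi$ at $p$, and the equation there reads
\[
\sum_au_{a\bar a}=\e e^f+\sum_a u_{a\bar j}\chi^{i\bar j}u_{i\bar a}.
\]
This bounds $\vp_{xx}(p)$. Q.E.D.

\subsection{Higher Order Estimates}

Fix $\e>0$, and suppose that $|\vp|$, $|\p_t\vp|$, $|\na\vp|$ and $|\na^2\vp|$ are bounded. By (\ref{subh}), $\sigma\leq C$. Since $G\leq C\chi$, we get $G\geq c\,\e\chi$ and $\sigma\geq c\,\e$, and the $h_a$ are bounded in terms of $\e$. So (\ref{local}) is a concave and uniformly parabolic equation in the real Hessian, or a uniformly elliptic one in case (D). The theorems of Evans and Krylov and the Schauder estimates then bound all derivatives of $\vp$ in terms of $\e$ and these quantities. The bounds hold up to $\p Y$ in case (D), and away from $t=0$ in case (P); see \cite[Chapter 17]{GT} and \cite[Chapter 14]{L}.

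\section{Proof of Theorems 1, 2 and 3}

We first compare solutions of (\ref{flow}) with weak subsolutions of (\ref{wzw}).

\begin{lemma}\label{comp}
In case {\rm(P)} or {\rm(D)}, assume that $s(\chi)+\Lambda\geq1$. Let $\vp$ be a smooth admissible solution of {\rm(\ref{flow})} which vanishes on the boundary, where now $\e\geq0$. Let $\gamma\in(0,1)$ satisfy $\gamma^{n+1}>\e\sup e^f$. Then every weak subsolution $\psi$ with $\psi\leq0$ on the boundary satisfies
\[
(1-\gamma)\psi\leq\vp+\gamma\Lambda t ,
\]
for $t<T$ in case {\rm(P)}.
\end{lemma}

\noindent{\it Proof.} In case (P), suppose not. For small $\gamma'>0$, the function $(1-\gamma)\psi-\vp-\gamma\Lambda t-\gamma'/(T-t)$ then has a positive maximum at an interior point. Apply Definition \ref{weak} with $(1-\gamma)q=\vp+\gamma\Lambda t+\gamma'/(T-t)$. At that point, for all lifts,
\[
\sum_a(\chi_\vp-\gamma\chi)(\hat h_a,\overline{\hat h_a})\geq\p_t\vp+\gamma\Lambda .
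\]
Adding a large vertical vector to $\hat h_1$ shows that $G\geq\gamma\chi$. Taking $\hat h_a=h_a$ shows that $\sigma\geq\gamma(s(\chi)+\Lambda)\geq\gamma$. Hence $\e e^f=\sigma\det_\chi G\geq\gamma^{n+1}$, a contradiction. Case (D) is the same without the terms in $t$. Q.E.D.

\bigskip\noindent
{\it Proof of Theorem \ref{T1}.} Extend $\vp_0$ smoothly. The extension is admissible over a collar of $\p B$. After multiplication by a cut-off function on $B$ it is admissible on all of $Y$, since on each fiber we are taking a convex combination of K\"ahler forms.

Let $\beta$ solve $\Delta_\eta\beta=1$ on $B$ with $\beta=0$ on $\p B$. Adding $M\beta$ to a potential increases $s$ by $M$, and changes neither the boundary values nor the fiber metrics. So we may assume that $\chi'=\chi_{\vp_0}$ has $s(\chi')\geq1$. Set $e^f=s(\chi')$, and let $M=C_0+m$. Replace $\chi$ by $\chi'+M\ddb\beta$, and translate all potentials accordingly. Then the boundary value is $0$, $s(\chi)\geq C_0+m$, and $\vp=-M\beta$ solves problem (D) for $\e=1$ and $\Omega=e^f\chi^n\wedge\eta^m$.

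The set of $\e\in(0,1]$ for which (D) has a smooth admissible solution $\vp^\e$ is open, because $\cL$ is elliptic and has no term of order zero. Lemmas \ref{C0}--\ref{bdry} give
\begin{equation}\label{unif}
\|\vp^\e\|_{C^2(Y)}\leq C
\end{equation}
with $C$ independent of $\e$. By \S2.7 the set is also closed in $(0,1]$. So $\vp^\e$ exists for all $\e\in(0,1]$.

Since $s(\chi_{\vp^\e})>0$, each $\vp^\e$ is a weak subsolution. With Lemma \ref{comp}, this gives for small $\e$
\[
\vp^\e\leq U\leq\vp^\e+C\e^{1/(n+1)} .
\]
By (\ref{unif}), $U\in C^{1,1}(Y)$. Clearly $U=0$ on $\p Y$ and $\chi_U\geq0$ on the fibers.

In a chart, $\vp^\e+C(|w|^2+|z|^2)$ is plurisubharmonic and converges uniformly. By the continuity theorem of Bedford-Taylor \cite{BT} and multilinearity, $\chi_{\vp^\e}^j\to\chi_U^j$ weakly for every $j$. For $C^{1,1}$ potentials these products agree with the pointwise ones. As $\chi_{\vp^\e}^{n+1}\wedge\eta^{m-1}=\frac{n+1}m\e\Omega$, we obtain (\ref{ae1}). Q.E.D.

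\bigskip\noindent
{\it Proof of Theorem \ref{T2}.} Replacing $\chi$ by $\chi_{\vp_0}$, we may assume that $\vp_0=0$. Take $f=0$, and choose $\Lambda$ with $s(\chi)+\Lambda\geq C_0+m$. The flow (\ref{flow}) has a solution $\vp^\e$ for a short time. By Lemma \ref{C0}(a), $|\p_t\vp^\e|\leq\max|s(\chi)|+\e$, so $v\leq CT$ on $[0,T]$. Lemmas \ref{C1} and \ref{C2} then give $\|\vp^\e(\cdot,t)\|_{C^2}\leq C_T$ for $t\leq T$, independently of $\e$. By \S2.7, $\vp^\e$ exists for all time.

As before, $\vp^\e$ is a weak subsolution, and Lemma \ref{comp} shows that $\vp^\e\to U$ uniformly on each $Y\times[0,T]$. The stated bounds on $U$ follow. The forms $\chi_{\vp^\e}^j$ are bounded and converge weakly to $\chi_U^j$ at each time. By Lemma \ref{C0}(a), the functions $\vp^\e-Ct^2$ are concave in $t$. Hence $\p_t\vp^\e\to\p_tU$ boundedly and almost everywhere. We can therefore pass to the limit in
\[
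\chi_{\vp^\e}^{n+1}\wedge\eta^{m-1}=\frac{n+1}m\big(\p_t\vp^\e\,\chi_{\vp^\e}^n\wedge\eta^m+\e\Omega\big),
\]
which gives (\ref{ae2}).

Let $\vp$ be a smooth admissible solution of the flow in (\ref{wzw}) on some time interval, with initial value $0$. It is a weak subsolution, so Lemma \ref{comp} for $\vp^\e$ gives $\vp\leq U$ on that interval. The same lemma with $\e=0$ and $\gamma\to0$ gives $U\leq\vp$. Q.E.D.

\bigskip\noindent
{\it Proof of Theorem \ref{T3}.} Here we can take $\Lambda=0$. Lemma \ref{C0} bounds $\vp$ and $\p_t\vp$ independently of $T$. By Lemmas \ref{C1} and \ref{C2} and \S2.7, the solution exists for all time, all its derivatives are bounded, and $\cL$ is uniformly parabolic on $Y\times[0,\infty)$.

We conclude as in \cite{Ca} and \cite[Lemma 7]{PT}. Apply the parabolic Harnack inequality on $Y\times[j,j+1]$ to the non-negative solutions $\sup_Y\p_t\vp(\cdot,j)-\p_t\vp$ and $\p_t\vp-\inf_Y\p_t\vp(\cdot,j)$ of $\cL\psi=0$. It shows that ${\rm osc}_Y\p_t\vp$ decreases by a fixed factor in each unit of time. By (\ref{cons}), $\p_t\vp$ vanishes somewhere at each time. Thus $|\p_t\vp|\leq Ce^{-ct}$, and $\vp$ converges in $C^\infty$ to an admissible stationary solution.

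The admissible functions form a convex set. So the difference of two stationary solutions satisfies a linear elliptic equation with no term of order zero, and is constant by the strong maximum principle. Q.E.D.

\section{Applications}

\subsection{Harmonic maps into the space of K\"ahler metrics}

If $N$ is a domain in ${\bf R}^m$, the first part of Theorem \ref{T4} is the case $B=N\times({\bf R}^m/{\bf Z}^m)$ of Theorem \ref{T1}. A general $N$ has no such complexification, but it has local ones, and these suffice.

\medskip\noindent
{\it Proof of Theorem \ref{T4}.} Let $m=\dim N$, and extend $N$ slightly beyond its boundary. Each point is the center of harmonic coordinates $x^a$, of uniform size and with uniform bounds, in which the metric is $\gamma_{ac}=\delta_{ac}+O(|x|^2)$. To see this, rescale a small ball in normal coordinates to unit size. To a Euclidean harmonic polynomial of degree at most $2$, associate the $2$-jet at the center of the $\Delta_N$-harmonic function with the same boundary values. This is an endomorphism of the space of such polynomials. It is close to the identity, hence onto. So there are harmonic functions $x^a$ with the same $2$-jets as the normal coordinates.

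In these coordinates $\Delta_N=\gamma^{ac}\p_a\p_c$. Introduce auxiliary variables $y^a$, put $w=x+iy$ and $\eta_{a\bar c}=\gamma_{ac}(x)$, and regard functions on $N\times X$ as independent of $y$. On this local model, $s(\omega_0+\ddb\vp)$ is one quarter of the left hand side of (\ref{tension}). We absorb this factor by rescaling time.

For a form $\omega_0+\ddb\vp$, the fiber block and the mixed block are tensors on $N\times X$, and the trace of the base block is $\frac14\Delta_N\vp$. It follows that Definition \ref{weak}, equation (\ref{flow}), the operators $\cL$ and $\Delta_\omega$, the function $\cF$, the horizontal lifts of vectors of $N$, and the metric $g$ are all globally defined on $N\times X$. In each model the equation has the form (\ref{local}), with $\eta_{a\bar c}=\delta_{ac}+O(|w|^2)$. The proofs of Theorems \ref{T1} and \ref{T2} used $d\eta=0$ only to produce such charts.

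We now repeat those proofs. The extrema in Lemmas \ref{C1} and \ref{C2} are taken over $N\times X$ and its tangent vectors, and the computation at an extremum is made in the local model. There $\xi$ is real, so the vectors $V$ and $Z$ of \S2.5 have no component along $y$. The field $V$ may depend on $y$ through $\ell$, but $\Theta(V)\leq0$ holds on each slice $y={\rm const}$, so $\Theta(V)$ still has a maximum at the center. The same applies to $\Xi$ in Lemma \ref{C1}. The proof of Lemma \ref{bdry} and the passage to the limit are local. Finally, in the model (\ref{ae1}) is exactly (\ref{ae3}), and (\ref{ae2}) is its parabolic version. Q.E.D.

\subsection{Polarized families}

The hypothesis of Theorem \ref{T3} can be checked algebraically through direct images, whose slopes also govern the approximate solutions in \cite{F}.

\begin{corollary}\label{cor}
Assume that $\p B=\emptyset$, and let $L\to Y$ be a holomorphic line bundle. Suppose that for some $j\geq1$ the sheaf ${\cal E}=\pi_*L^j$ is locally free, that $L^j$ embeds $Y$ in the bundle ${\bf P}({\cal E})$ of one-dimensional quotients, and that every non-zero torsion-free quotient of ${\cal E}$ has positive $\eta$-degree. Then every smooth volume form on $Y$ of total mass $c_1(L)^{n+1}\cdot[\eta]^{m-1}$ equals $\theta^{n+1}\wedge\eta^{m-1}$ for some smooth $\theta\in c_1(L)$ which is positive on the fibers.
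\end{corollary}

\noindent{\it Proof.} By a theorem of Li-Zhang-Zhang \cite{LZZ}, a holomorphic vector bundle whose non-zero torsion-free quotients all have positive degree carries a Hermitian metric with positive definite mean curvature. The curvature form of the induced metric on ${\cal O}(1)$ is positive on the fibers, and its $s$ is at least the smallest eigenvalue of the mean curvature. Restriction to $Y$ leaves fewer lifts in (\ref{s}), so it can only increase $s$. Thus $c_1(L)$ contains a form $\chi$ with $s(\chi)>0$, and Theorem \ref{T3} applies. Q.E.D.

\subsection{Concluding Remarks}

When $Y$ is the product of a domain in ${\bf C}^m$ with $X$, Wu \cite{W1,W2} uses the envelope of the functions which are subharmonic on holomorphic graphs, after adding local potentials of $\omega_0$. Such functions satisfy Definition \ref{weak}, and our $\vp^\e$ are among them. So his envelope is the function $U$ of Theorem \ref{T1}.

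If $B$ is the product of an annulus with a flat complex torus, and the data do not depend on the torus, then neither do the $\vp^\e$. In that case $U$ is the solution for the annulus alone. By \cite{DL}, it need not be $C^2$. Thus Theorem \ref{T1} is optimal for every $m$, and the same holds for the Dirichlet problem in Theorem \ref{T4}.

We do not claim that the solution in Theorem \ref{T2} stays smooth or positive on the fibers, and its $C^{1,1}$ bound may grow with $T$. It would be interesting to know whether it converges, after normalization, under the stability condition of \cite{FLW}, and whether in general $\p_tU$ recovers the Harder-Narasimhan data of \cite{F} as $t\to\infty$.

\begin{thebibliography}{99}
\small

\bibitem{BT} E. Bedford and B.A. Taylor, {\it The Dirichlet problem for a complex Monge-Amp\`ere equation}, Invent. Math. 37 (1976).

\bibitem{B05} Z. B\l ocki, {\it On uniform estimate in Calabi-Yau theorem}, Sci. China Ser. A 48 (2005).

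\bibitem{B12} Z. B\l ocki, {\it On geodesics in the space of K\"ahler metrics}, in Advances in Geometric Analysis, Adv. Lect. Math. 21, International Press, 2012.

\bibitem{CKNS} L. Caffarelli, J.J. Kohn, L. Nirenberg and J. Spruck, {\it The Dirichlet problem for nonlinear second-order elliptic equations II}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{Ca} H.-D. Cao, {\it Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds}, Invent. Math. 81 (1985).

\bibitem{CNX} G. Chen, S. Nie and Y. Xu, {\it A numerical criterion for complex Hessian type equations on projective manifolds}, arXiv:2608.03815.

\bibitem{Ch} X.X. Chen, {\it The space of K\"ahler metrics}, J. Differential Geom. 56 (2000).

\bibitem{CTW} J. Chu, V. Tosatti and B. Weinkove, {\it On the $C^{1,1}$ regularity of geodesics in the space of K\"ahler metrics}, Ann. PDE 3 (2017).

\bibitem{DL} T. Darvas and L. Lempert, {\it Weak geodesics in the space of K\"ahler metrics}, Math. Res. Lett. 19 (2012).

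\bibitem{D99} S.K. Donaldson, {\it Symmetric spaces, K\"ahler geometry and Hamiltonian dynamics}, Amer. Math. Soc. Transl. Ser. 2, 196 (1999).

\bibitem{FLW} H. Feng, K. Liu and X. Wan, {\it Geodesic-Einstein metrics and nonlinear stabilities}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{F} S. Finski, {\it About Wess-Zumino-Witten equation and Harder-Narasimhan potentials}, preprint, 2024.

\bibitem{FLZZ} J. Fu, X. Li, D. Zhang and Z. Zhang, {\it Nakai-Moishezon type criteria for Hessian type equations on compact K\"ahler manifolds}, arXiv:2609.40238.

\bibitem{GT} D. Gilbarg and N.S. Trudinger, {\it Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{G98} B. Guan, {\it The Dirichlet problem for complex Monge-Amp\`ere equations and regularity of the pluri-complex Green function}, Comm. Anal. Geom. 6 (1998).

\bibitem{G14} B. Guan, {\it Second-order estimates and regularity for fully nonlinear elliptic equations on Riemannian manifolds}, Duke Math. J. 163 (2014).

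\bibitem{LZZ} C. Li, C. Zhang and X. Zhang, {\it Mean curvature positivity and rational connectedness}, arXiv:2112.00488.

\bibitem{L} G.M. Lieberman, {\it Second order parabolic differential equations}, World Scientific, 1996.

\bibitem{PT} D.H. Phong and D.T. T\^o, {\it Fully non-linear parabolic equations on compact Hermitian manifolds}, arXiv preprint, 2017; Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021). We use the numbering of the preprint.

\bibitem{RZ} Y.A. Rubinstein and S. Zelditch, {\it Bergman approximations of harmonic maps into the space of K\"ahler metrics on toric varieties}, J. Symplectic Geom. 8 (2010).

\bibitem{Sze} G. Sz\'ekelyhidi, {\it Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. 109 (2018).

\bibitem{Ts} K. Tso, {\it On an Aleksandrov-Bakel'man type maximum principle for second-order parabolic equations}, Comm. Partial Differential Equations 10 (1985).

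\bibitem{WW} X. Wan and X. Wang, {\it Remarks on the geodesic-Einstein metrics of a relative ample line bundle}, preprint, 2018.

\bibitem{W1} K.-R. Wu, {\it A Wess-Zumino-Witten type equation in the space of K\"ahler potentials in terms of Hermitian-Einstein metrics}, Anal. PDE 16 (2023).

\bibitem{W2} K.-R. Wu, {\it A potential theory for the Wess-Zumino-Witten equation in the space of K\"ahler potentials}, preprint, 2024.

\bibitem{Y} S.-T. Yau, {\it On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}

\end{document}
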